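\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\esf}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Finite topology minimal surfaces in closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
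We prove that a complete, embedded minimal surface of finite topology in an
arbitrary closed Riemannian three-manifold has positive injectivity radius and
bounded curvature, unless one of its ends converges to a stable minimal sphere
or projective plane. For closed ambient spaces this removes the hypothesis of
local homogeneity from a theorem of Meeks and P\'erez. The exception is known to
occur. We also show that compactness cannot be weakened to bounded geometry:
$\R^3$ carries a metric of bounded geometry, with no closed minimal surfaces,
that admits a properly embedded minimal annulus of injectivity radius zero.
\end{abstract}

\section{Introduction.}
In this paper we use least-area surfaces and minimal laminations to find out how
a complete, embedded minimal surface of finite topology can have injectivity
radius zero. Meeks and P\'erez~\cite{mp} proved that this never happens in a
complete, locally homogeneous three-manifold with positive injectivity radius.
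We show that in a closed three-manifold no symmetry is needed.

Throughout, \emph{embedded} means injectively immersed, and a minimal surface is
\emph{stable} if its two-sided cover is stable. We call an embedded minimal
sphere or projective plane \emph{exceptional} if it is stable and has no
neighborhood that is smoothly foliated by closed minimal surfaces.

\begin{theorem}\label{main}
Let $M$ be a complete, embedded minimal surface of finite topology in a closed
Riemannian three-manifold $N$. Then either $M$ has positive injectivity radius
and bounded second fundamental form, or some end of $M$ converges to an
exceptional sphere or projective plane of $N$.
\end{theorem}

An end \emph{converges} to $L$ if its distance to $L$ tends to zero at infinity
and it accumulates at every point of $L$. Locally homogeneous manifolds contain
no exceptional surfaces (Remark~\ref{homog}), so Theorem~\ref{main} contains the
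theorem of~\cite{mp} for closed $N$. The other earlier results also assume
special ambient geometry: Colding and Minicozzi~\cite{cm2} treated $\R^3$, and
Meeks and Rosenberg~\cite{mr} treated manifolds of nonpositive sectional
curvature and products of a surface with $\R$. Theorem~\ref{main} assumes
nothing about the curvature, symmetry or topology of $N$. In particular, stable
surfaces that are noncompact or of positive genus, other than projective planes,
are never an obstruction.

The second alternative cannot be omitted. Colding and De Lellis~\cite{cd}
constructed a metric of positive scalar curvature on $\esf^3$ with a complete,
embedded minimal plane whose end converges, through smaller and smaller necks,
to a strictly stable sphere. Theorem~\ref{main} says that in a closed manifold
the injectivity radius can only degenerate along an end that converges in this
way to a stable sphere or projective plane.

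The proof also applies to complete manifolds that are \emph{mean convex at
infinity}. By this we mean that there is a proper function
$f\colon N\to[0,\infty)$ whose sufficiently high level sets are regular, with
nonzero mean curvature vector pointing to the side where $f$ decreases.
Asymptotically flat manifolds are examples.

\begin{corollary}\label{cor}
Let $N$ be closed, or complete and mean convex at infinity, and let $M\subset N$
be a complete, embedded minimal surface of finite topology. Then:
\begin{enumerate}
\item The closure $\ov M$ is a minimal lamination outside a finite union of
exceptional surfaces.
\item If $N$ has no exceptional surfaces, then $\ov M$ is a minimal lamination
of $N$.
\item If $N$ is closed, has positive scalar curvature and has no exceptional
surfaces, then $M$ is compact.
\end{enumerate}
\end{corollary}

It is natural to look for a common generalization of Theorem~\ref{main} and of
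the noncompact cases of~\cite{mp}, for manifolds of bounded geometry with no
exceptional surfaces in any pointed limit. This generalization is false.

\begin{theorem}\label{example}
There is a complete metric $g$ on $\R^3$, with positive injectivity radius and
with the curvature and all its covariant derivatives bounded, such that:
\begin{enumerate}
\item Neither $(\R^3,g)$ nor any of its pointed limits contains a closed minimal
surface.
\item $(\R^3,g)$ contains a properly embedded minimal annulus of injectivity
radius zero.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not reprove the noncompact cases of~\cite{mp}. We also do not decide
whether every strictly stable sphere is the limit of a complete embedded minimal
end; related questions are raised in~\cite{cd}.
\end{remark}

We write $B_N(p,r)$ for metric balls, $I_M$ for the injectivity radius function
and $\sigma$ for second fundamental forms. Two minimal surfaces \emph{cross} if
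they are transverse at some common point. Minimal surfaces that meet at an
interior point and do not cross coincide near that point. A surface is
\emph{complete in} an open set $U$ if each of its paths of finite length that
converges in $U$ converges in the surface. Closed sets converge in the Hausdorff
sense on compact subsets, and we pass to subsequences freely.

\begin{definition}
An \emph{annular end} in $N$ is a complete, embedded minimal surface $E$
diffeomorphic to $\esf^1\times[0,\infty)$. Its \emph{limit set} $\Lim(E)$
consists of the limits in $N$ of sequences that diverge in $E$. A sequence
$x_n\in E$ is \emph{thin} if it diverges in $E$, converges in $N$, and
$I_E(x_n)\to0$. A \emph{barrier} in an open set $U\subset N$ is a relatively
closed subset of $U$ that is a union of open minimal disks.
\end{definition}

We will use the following known results.
\begin{enumerate}[(T1)]
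\item Suppose that $x_n$ diverges in an annular end $E$ and converges in $N$,
and that $I_E\ge r$ on $B_E(x_n,r)$ for some $r>0$. Then $|\sigma_E|(x_n)$ is
bounded. This is the local form of the Minimal Lamination Closure
Theorem~\cite{mr}: by Theorem~13 of~\cite{mr}, the $x_n$ lie in disjoint disks
properly embedded in a fixed ball, and the one-sided curvature estimate
(Corollary~0.4 of~\cite{cm1}) applies to these disks.
\item Limit leaves of a minimal lamination are stable~\cite{mpr1}. Over a
compact subset of $N$, a stable surface satisfies $|\sigma|\le c/\min\{1,d\}$,
where $d$ is the intrinsic distance to its boundary~\cite{sc}.
\item A minimal lamination of $B_N(p,r)-\{p\}$ on which $|\sigma|\,d_N(p,\cdot)$
is bounded near $p$ extends across $p$ to a minimal lamination, whose curvature
is bounded near $p$ (Theorem~1.1 of~\cite{mpr2}).
\item Let $\Lambda$ be a limit of barriers in $U$. If near $y\in\Lambda$ the set
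$\Lambda$ lies on one side of a minimal disk $D$ through $y$, then $\Lambda$
contains a neighborhood of $y$ in $D$. This is White's strong barrier principle
for $(2,0)$ sets; see Theorem~3.1 and Section~7 of~\cite{wh}.
\item A bounded annular end with a thin sequence contains a divergent sequence
of simple closed curves $\g_n$, of lengths $\ell_n\to0$, such that the integral
of the unit conormal along $\g_n$, computed in normal coordinates, has norm at
least $c\,\ell_n$ for some $c>0$. This follows from the Local Picture Theorem on
the Scale of Topology~\cite{mpr3}, as explained in Section~2 of~\cite{mp}.
\end{enumerate}

Short geodesic loops cut infinitely many disjoint compact pieces out of an end.
Least-area surfaces placed between the pieces show that they converge to a
lamination. The main step is to prove that this lamination is a single leaf with
finite fundamental group, a statement similar in spirit to Haefliger's theorem
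on limits of compact leaves~\cite{ha}. Placing a least-area surface between two
disjoint minimal surfaces is the idea of Hoffman and Meeks~\cite{hm}, and it is
combined with (T3) in Section~2 of~\cite{mpr4}. Completing a complementary
region is a standard device from foliation theory~\cite{di}. A lifting argument
is used by Bernstein and Tinaglia~\cite{bt} to restrict the topology of limits
of minimal disks. The flux argument in Assertion~\ref{flux} adapts those
of~\cite{mp,mr} to a setting without Killing fields.

\section{Proof of The Theorem~\ref{main} and Corollary~\ref{cor}.}
Both results will follow from the next property, which we prove in
Assertions~\ref{sep}--\ref{flux}.
\begin{quote}
(End) Let $E$ be an annular end in a complete three-manifold $N$. Suppose that
$E$ is bounded or that $N$ is mean convex at infinity. If $E$ has a thin
sequence, then $E$ converges to an exceptional surface.
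\end{quote}

\begin{assertion}\label{sep}
Let $X_1,X_2$ be disjoint barriers in an open set $U\subset N$, and let $V$ be
an open set with compact closure in $U$. Then there is a minimal lamination $\G$
of $V$ such that:
\begin{enumerate}
\item Every path in $V$ from $X_1$ to $X_2$ meets $\G$.
\item $\G$ crosses no minimal disk contained in $X_1\cup X_2$.
\item $|\sigma_\G|\le c/\min\{1,d_N(\cdot,\partial V)\}$, where $c$ depends only
on a compact subset of $N$ containing $V$.
\end{enumerate}
\end{assertion}
\begin{proof}
Let $d_i$ be the distance to $X_i$. Choose $\kappa>0$ with
$\mathrm{Ric}\ge-\kappa$ near $\ov V$, and a smooth function $\phi$ that equals
$1$ near $X_1\cap\ov V$ and $-1$ near $X_2\cap\ov V$. For small $\ve>0$, let $W$
minimize
\[
\cF(W)=\mathrm{Per}(W;V)-2\kappa\ve\int_W\phi
\]
among the sets $W\subset V$ of finite perimeter that contain $V\cap\{d_1<\ve\}$
and miss $\{d_2<\ve\}$. A regular superlevel set of $\phi$ is admissible, so a
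minimizer exists.

We claim that $\partial W$ does not touch the obstacles. Let $y\in V$ satisfy
$d_1(y)=\ve$. A nearest point of $X_1$ lies in a minimal disk contained in
$X_1$. By the Riccati equation, the Laplacian of the distance to this disk is at
most $\kappa s$ at distance $s$, up to the first focal point. Bend the disk
slightly away from $y$, so that $y$ is not focal, and add $d_N(y,\cdot)^4$ to
its distance function. This gives a smooth function $f$ on a small ball about
$y$ with
\[
f(y)=\ve,\qquad f\ge d_1+d_N(y,\cdot)^4,\qquad \nabla f\ne0,\qquad
\dv\frac{\nabla f}{|\nabla f|}<2\kappa\ve .
\]
For small $\eta>0$, the set $T=\{f<\ve+\eta\}-W$ has compact closure in this
ball, because $d_1\ge\ve$ on $T$. By the divergence theorem,
\[
\cF(W\cup T)-\cF(W)\le\int_T\Big(\dv\frac{\nabla f}{|\nabla f|}-2\kappa\ve\Big).
\]
Hence $T$ has measure zero, and $W$ contains a neighborhood of $y$. The same
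argument applies to $V-W$ along $\{d_2=\ve\}$, which proves the claim.

Thus $\G_\ve=V\cap\partial W$ minimizes $\cF$ locally without constraints. It is
a smooth, two-sided, properly embedded surface in $V$ with mean curvature
$2\kappa\ve\phi$, and it is stable for $\cF$. It misses $X_1\cup X_2$ and
separates $X_1$ from $X_2$ in $V$. Once $\ve\phi$ is small in $C^2$, the usual
blow-up argument gives the estimate in item~3 for $\G_\ve$, because complete
two-sided stable minimal surfaces in $\R^3$ are planes~\cite{fs}. As $\ve\to0$,
a subsequence converges to a minimal lamination $\G$, and the three properties
pass to the limit.
\end{proof}

From now on $E$ and $N$ satisfy the hypotheses of (End). Fix a thin sequence
$x_n$, with limit $p\in N$.

\begin{assertion}\label{pieces}
There exist $r>0$ and a divergent sequence of pairwise disjoint compact domains
$S_k\subset\Int(E)$ such that:
\begin{enumerate}
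\item Each $S_k$ is a disk or an annulus. Its boundary curves are loops based at
points of the thin sequence, and their lengths tend to zero. In particular,
$\partial S_k\to p$.
\item No $S_k$ is contained in $B_N(p,r)$, and all the $S_k$ lie in one compact
subset of $N$.
\end{enumerate}
\end{assertion}
\begin{proof}
By the Gauss equation, the curvature $K_E$ is at most some $c>0$ near $p$. So
for large $n$ there is a simple geodesic loop $\g_n$ of length $2I_E(x_n)$ based
at $x_n$. We may assume that these loops are disjoint, and that they are all
trivial or all nontrivial in $E$. Choose $r$ so small that the Hessian of
$d_N(p,\cdot)^2$ is at least the metric on $B_N(p,r)$. Then every compact
minimal surface $S\subset B_N(p,r)$ satisfies
\begin{equation}\label{iso}
\mathrm{Area}(S)\le r\,\mathrm{length}(\partial S).
\end{equation}

Suppose that the $\g_n$ bound disks in $E$. A compact connected set that
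contains $\partial E$ and misses $\g_n$ also misses the disk bounded by $\g_n$.
So the disks diverge, and a subsequence $S_k$ of them is pairwise disjoint. By
Gauss--Bonnet, $\int_{S_k}K_E\ge\pi$. In view of (\ref{iso}), $S_k$ is not
contained in $B_N(p,r)$ for large $k$.

Suppose that the $\g_n$ are nontrivial. By the intrinsic monotonicity formula,
the balls $B_E(x_n,1)$ have area bounded below, so $E$ has infinite area. We can
therefore choose disjoint annuli $S_k$, each bounded by two of the loops and of
area at least $1$. Again (\ref{iso}) shows that $S_k\not\subset B_N(p,r)$ for
large $k$.

The last statement is clear if $E$ is bounded. If $N$ is mean convex at
infinity, it follows from the maximum principle.
\end{proof}

We call the $S_k$ the \emph{pieces} of the thin sequence. They converge to a
compact connected set $Z$ that contains $p$ and is not a point.

\begin{assertion}\label{lam}
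$Z$ is a minimal lamination of $N$ with bounded curvature. It crosses no minimal
surface that is disjoint from $S_k$ for all large $k$, and it is disjoint from
$\Int(E)$.
\end{assertion}
\begin{proof}
Choose $R$ such that $B_N(p,R-1)$ contains all the pieces, and $r_k\to0$ such
that $B_N(p,r_k)$ contains $\partial S_k\cup\partial S_{k+1}$. Apply
Assertion~\ref{sep} to $S_k$ and $S_{k+1}$ in $B_N(p,R)-\ov B_N(p,r_k)$. The
resulting laminations $\G_k$ converge to a minimal lamination $\G$ of
$B_N(p,R)-\{p\}$, and $|\sigma_\G|\,d_N(p,\cdot)$ is bounded near $p$.

Let $x\in Z-\{p\}$ and take $y_k\in S_k$ converging to $x$. The segment from
$y_k$ to $y_{k+1}$ meets $\G_k$. Hence $x\in\G$, and there are disks
$D_k\subset\G_k$ that converge smoothly to a neighborhood $D$ of $x$ in its
leaf. Let $B$ be a small ball about $x$, and let $C_k$ be the component of
$S_k\cap B$ that contains $y_k$. Since $C_k$ does not cross $D_k$, it lies on
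one side of $D_k$. By (T4), the limit of the $C_k$ contains a neighborhood of
$x$ in $D$. Thus $Z-\{p\}$ is a union of leaves of $\G$, and by (T3) $Z$ is a
minimal lamination with bounded curvature.

Let $F$ be a minimal surface through $x$ that misses the $S_k$. If $B$ is small,
then $C_k$ lies on one side of $F$. As the $C_k$ accumulate on a neighborhood of
$x$ in $D$, the surface $F$ is not transverse to $D$ at $x$. A crossing at $p$
would produce crossings at nearby points, so $Z$ does not cross $F$.

This applies to each small disk in $\Int(E)$. Hence $Z\cap\Int(E)$ is open and
closed in $\Int(E)$. If it were nonempty, then $E\subset Z$ would have bounded
curvature, and $E$ would have no thin sequence.
\end{proof}

\begin{assertion}\label{sphere}
$Z$ is a stable embedded minimal sphere or projective plane.
\end{assertion}
\begin{proof}
There is $\de>0$ such that each $x\in Z$ lies in an open lamination box
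$Q_x\supset B_N(x,3\de)$ that is too small to contain a piece, and in which the
plaques of $Z$ are graphs of small gradient over a disk. We call the components
of $Q_x-Z$ \emph{gaps}. We will use the following property twice.
\begin{quote}
(P) If components $C_k$ of $S_k\cap Q_x$ converge to a nonempty subset $\Lambda$
of a plaque $D$, then $\Lambda=D$.
\end{quote}
Indeed, each $C_k$ is connected and reaches $\partial Q_x$, so
$\Lambda\ne\{p\}$. By (T4), $\Lambda-\{p\}$ is open and closed in the connected
set $D-\{p\}$.

Let $\Omega$ be the component of $N-Z$ that contains $\Int(E)$, and let
$(\wh\Omega,\wh d)$ be its completion in the path metric. It is obtained by
attaching to each gap in $\Omega$ the plaques that bound it. Thus $\wh\Omega$ is
a connected, complete Riemannian manifold with boundary, and each gap in
$\Omega$ has compact closure in $\wh\Omega$. The natural map $\wh\Omega\to N$
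restricts on each boundary component to a covering of a leaf of $Z$.

\smallskip
\noindent{\bf Step 1. The pieces stay in a compact subset of $\wh\Omega$.}
Otherwise there are points $y_k\in S_k$ that diverge in $\wh\Omega$. For each
compact $K\subset\wh\Omega$, the union of the bounded components of
$\wh\Omega-K$ is bounded. So there are proper arcs $\tau_k$ in $\wh\Omega$,
starting at $y_k$, such that each compact set meets only finitely many of them.
Since $S_k$ is compact, there is a point $z_k\in\tau_k$ with
\begin{equation}\label{front}
\wh d(z_k,S_k)=\de .
\end{equation}
Let $w_k\in S_k$ be a point nearest to $z_k$. The $w_k$ diverge in $\wh\Omega$,
and we may assume that they converge in $N$ to a point $x\in Z$. Hence we may
assume that they lie in distinct gaps $V_k$ of $Q_x$, ordered monotonically. As
$V_k$ lies between $w_{k-1}$ and $w_{k+1}$, the gaps $V_k$ converge to the
plaque $D$ through $x$.

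By (P), the components $C_k\subset V_k$ of $S_k\cap Q_x$ through $w_k$ converge
to all of $D$. The point $z_k$ lies in the closure of $V_k$, within distance
$\de$ of $w_k$. Since $V_k$ is the region between two graphs of small gradient,
$\wh d(z_k,C_k)\to0$. This contradicts (\ref{front}).

\smallskip
\noindent{\bf Step 2. $Z$ is a sphere or a projective plane.}
The pieces are connected, converge to $Z$ and stay in a compact subset of
$\wh\Omega$. So we may assume that they lie in shrinking collars of a fixed
compact subset of one component $F$ of $\partial\wh\Omega$. The group
$\pi_1(S_k)$ is trivial or is generated by a loop whose length tends to zero.
Hence the normal projection $S_k\to F$ lifts to a map
$\Pi_k\colon S_k\to\wt F$ into the universal cover of $F$.

Suppose that $\wt F$ is noncompact. It is complete and $\Pi_k(S_k)$ is compact,
so there is a point $z_k\in\wt F$ at distance exactly $\de$ from $\Pi_k(S_k)$.
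Let $\Pi_k(w_k)$ be a nearest point. After composing with deck transformations,
we may assume that $\Pi_k(w_k)$ converges to a point $\wt x\in\wt F$. Let
$x\in Z$ be its image, and let $D$ be the plaque of $Q_x$ through $x$. The
components $C_k$ of $S_k\cap Q_x$ through $w_k$ lie in shrinking collars of $D$.
By (P), they converge to all of $D$. As $C_k$ is connected, $\Pi_k(C_k)$ becomes
dense in the ball of radius $2\de$ about $\wt x$ in $\wt F$. This ball contains
$z_k$, which is a contradiction.

Thus $\wt F$ is compact, and the leaf $L$ covered by $F$ is a sphere or a
projective plane. The pieces converge into $L$ and $Z$ is a union of leaves, so
$Z=L$.

\smallskip
\noindent{\bf Step 3. $L$ is stable.}
Suppose not, and let $J$ be the Jacobi operator of the two-sided cover of $L$.
Points have zero capacity, so this cover contains a smooth compact domain $K$,
disjoint from the preimage of $p$, whose first Dirichlet eigenvalue is negative.
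A small perturbation of the first eigenfunction gives a function $u$ with $u=0$
on $\partial K$, $u>0$ in $\Int(K)$ and $Ju>0$ on $K$. For some small $s_0>0$,
the normal graphs of $su$ with $0<|s|\le s_0$ have nonzero mean curvature vector
pointing away from $L$. For large $k$, the piece $S_k$ meets the union of these
graphs, but $\partial S_k$ does not, and $S_k\cap L=\emptyset$. The graph with
the least $|s|$ that meets $S_k$ then contradicts the maximum principle.
\end{proof}

\begin{assertion}\label{conv}
$E$ converges to $L=Z$.
\end{assertion}
\begin{proof}
Replacing $E$ by a smaller end, we assume that $E\cap L=\emptyset$. Let $\cS$ be
the closed set of limits of thin sequences. Assertions~\ref{lam}
and~\ref{sphere} apply to every thin sequence. So each point of $\cS$ lies on a
closed stable surface that misses $\Int(E)$ and does not cross $L$.

By (T1), $\ov E$ is a minimal lamination in $N-(\cS\cup\partial E)$. In this
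open set, $\Lim(E)$ is the union of the limit leaves, which are stable by (T2).
The leaf $\Int(E)$ is not stable, since the curvature estimate in (T2) would
rule out thin sequences. Hence $\Lim(E)\cap\Int(E)=\emptyset$.

Let $U$ be a small tubular neighborhood of $L$ disjoint from $\partial E$, and
let $C$ be a component of $U-L$. We claim that $\cK=\Lim(E)\cap C$ does not
accumulate on $L$. Suppose that it does, so that $E\cap C$ accumulates on $L$
too. If $L$ is one-sided we work in the two-sheeted cover of $U$, to which $C$
lifts isometrically. Thus we may assume that $U=L\times(-a,a)$ and
$C=L\times(0,a)$, and we may decrease $a$ freely. We first note the following
form of Reeb stability.
\begin{quote}
(R) A family of embedded minimal surfaces in $C$ cannot accumulate on $L$ if its
members are complete in $U$, do not cross $E$, and have uniformly bounded
curvature.
\end{quote}
Indeed, a member that comes close to $L$ contains a small graph. By the Harnack
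inequality, this graph can be continued along all paths in $L$ of bounded
length. Since $\pi_1(L)$ is finite, we obtain a closed minimal surface
$G\subset C$ that is a finite-valued graph over $L$. If $G$ met $E$ it would be
contained in $E$, which is impossible. But $E$ is connected, has points between
$G$ and $L$, and has its boundary outside $U$. This proves (R).

Apply (R) to the closed stable surfaces through the points of $\cS\cap C$. We
conclude that $\cS\cap C=\emptyset$ after decreasing $a$. Hence $\cK$ is a
minimal lamination of $C$ with stable leaves, disjoint from $E$, and $\cK\cup L$
is a barrier in $U$.

Next apply (R) to $E\cap C$. The curvature of $E\cap C$ must be unbounded near
$L$, so by (T1) there is a thin sequence in $C$ that converges to a point of
$L$. Let $S_k$ now denote its pieces. They converge to a closed surface that
meets $L$ and does not cross it, hence to $L$. As they are connected and miss
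$L$, they lie in $C$. Their boundaries converge to a set $P\subset L$, which
consists of one point, or of at most two if we have passed to the cover. By
(T4), the $S_k$ accumulate at every point of $L$.

We next show that the leaves of $\cK$ are complete in $U-P$. Otherwise, a path
$\tau$ of finite length in a leaf of $\cK$ converges to a point $y\in L-P$.
Apply Assertion~\ref{sep} to $S_k$ and $\cK\cup L$ in a fixed ball about $y$
away from $P$, and call the resulting laminations $\G_k$. There are paths in $C$
from $S_k$ to $\cK$ that shrink to $y$. So $\G_k$ contains points of $C$
converging to $y$. The leaves through these points have bounded curvature and do
not cross $L$. Hence they contain positive graphs $G_k$ over a fixed disk about
$y$ in $L$, and $G_k$ converges to this disk. A final subarc of $\tau$ lies over
the disk. For large $k$ it starts above $G_k$ and ends below $G_k$, so it meets
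$G_k$. As $G_k$ does not cross $\cK$, the subarc stays in $G_k$ from then on.
This is impossible, since $\tau$ converges to $y$.

By (T2), $|\sigma_\cK|\,d_N(P,\cdot)$ is now bounded near $L$, and $\cK\cup L$
is a minimal lamination of $U-P$. By (T3) it extends across $P$. So the leaves
of $\cK$ are complete in $U$ and have bounded curvature near $L$. This
contradicts (R) and proves the claim.

It follows that for all small $s>0$, the compact set $\{d_N(\cdot,L)=s\}$ misses
$\Lim(E)$. Hence it misses a smaller end $E_s\subset E$. Since $E_s$ is
connected and accumulates on $L$, it lies within distance $s$ of $L$.
\end{proof}

\begin{assertion}\label{flux}
$L$ is exceptional.
\end{assertion}
\begin{proof}
Suppose that a neighborhood of $L$ is smoothly foliated by closed minimal
surfaces. Pass to the two-sheeted cover if $L$ is one-sided. Using the
orthogonal trajectories, we write the metric on $L\times[0,a]$ as
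$\varphi^2dt^2+g_t$, where the level sets of $t$ are minimal. Thus the area
element of $g_t$ does not depend on $t$. By Assertion~\ref{conv} we may assume
that $E\subset L\times(0,a)$ and that $t\to0$ at infinity in $E$. Below,
$\nabla$ and $\dv$ refer to $E$.

Let $Y$ be $\partial_t$, or a divergence-free vector field on $(L,g_0)$ extended
independently of $t$. The Lie derivative of the metric along $Y$ is the sum of a
multiple of $dt^2$ and a trace-free symmetric tensor on the level sets. Taking
its trace on a tangent plane of $E$ gives
\begin{equation}\label{div}
|\dv Y|\le c\,|\nabla t|^2 .
\end{equation}
The tangential part of $\partial_t$ is $\varphi^2\nabla t$, and $E$ is minimal.
Hence
\begin{equation}\label{height}
|\dv(\varphi^2\nabla t)|\le c\,|\nabla t|^2 .
\end{equation}
Let $\g_n$ be the curves in (T5). We may assume that they converge to a point
$q\in L$, and that one of the following cases holds for all $n$.

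\smallskip
\noindent{\bf Case A: $\g_n$ is nontrivial in $E$.}
By (\ref{height}), $w=e^{-\lambda t}$ satisfies $\dv(\varphi^2\nabla w)\ge0$ for
a large constant $\lambda$. Fix a regular value $s$ of $t|_E$ with
$0<s<\min_{\partial E}t$. For large $n$, integrate this inequality over the
compact part of $\{t\le s\}$ that lies between $\partial E$ and $\g_n$. The
boundary term on $\{t=s\}$ is a fixed negative number, and the one on $\g_n$ is
$O(\ell_n)$. This is a contradiction.

\smallskip
\noindent{\bf Case B: $\g_n$ bounds a disk $\Delta_n\subset E$.}
By the maximum principle, the oscillation of $t$ on $\Delta_n$ is $O(\ell_n)$.
Multiply $\dv(\varphi^2\nabla t)$ by $t-\min_{\Delta_n}t$, integrate by parts
and use (\ref{height}). This gives $\int_{\Delta_n}|\nabla t|^2=O(\ell_n^2)$. By
(\ref{div}), the flux of each field $Y$ across $\g_n$ is $O(\ell_n^2)$. Three
such fields form a basis of $T_qN$, so the integral of the conormal along $\g_n$
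is $O(\ell_n^2)$. This contradicts (T5).
\end{proof}

This completes the proof of property (End).

\begin{proof}[Proof of Theorem~\ref{main}]
Outside a compact set, $M$ consists of finitely many annular ends. If one of
them has a thin sequence, it converges to an exceptional surface by (End).
Otherwise $I_M$ is bounded away from zero, since $N$ is compact, and then
$|\sigma_M|$ is bounded by (T1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By (End), the limits of all thin sequences lie in finitely many exceptional
surfaces, at most one for each end. Away from them the curvature of $M$ is
locally bounded by (T1). This proves items~1 and~2. In item~3, if $M$ is
noncompact then the lamination $\ov M$ has a limit leaf on which $M$
accumulates. This leaf is stable, so it is a sphere or a projective plane by
Theorem~2.13 of~\cite{mpr5}. Reeb stability then forces $M$ to be compact, a
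contradiction.
\end{proof}

\begin{remark}\label{homog}
A complete, locally homogeneous three-manifold has no exceptional surfaces. A
stable sphere or projective plane lifts to a stable sphere in the universal
cover, which is homogeneous. Some Killing field is not tangent to this sphere.
Its normal component is a Jacobi function, which by stability has no zeros. So
its flow foliates a neighborhood of the sphere by minimal spheres. By the
maximum principle every nearby minimal sphere is a leaf, and so the foliation
descends.
\end{remark}

\section{Proof of Theorem~\ref{example}.}
As in~\cite{cd}, we reduce to an ordinary differential equation by rotational
symmetry. In cylindrical coordinates $(\rho,\theta,t)$ on $\R^3$, let
\[
g=d\rho^2+\rho^2d\theta^2+b^2dt^2,\qquad b=\frac{e^{\psi}}{\cosh\rho},
\]
where $\psi=\psi(\rho,t)\in[0,1]$ will be chosen below. This metric is complete.
A curve $(\rho,t)$, parameterized by arclength, generates a minimal surface of
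revolution if
\[
\rho'=\cos\alpha,\qquad b\,t'=\sin\alpha,\qquad
\alpha'=-\sin\alpha\;\partial_\rho\log(\rho b).
\]
Put $\beta(\rho)=\rho/\cosh\rho$ and $F=\beta(\rho)\sin\alpha$. Along a solution
with $0<\alpha<\pi$,
\begin{equation}\label{F}
(\log F)'=-\rho'\,\partial_\rho\psi .
\end{equation}
The function $\beta$ has a single critical point and tends to zero at $0$ and at
$\infty$. Moreover, $-1<(\log\beta)'<0$ for $\rho\ge2$. Where $\psi=0$, the
quantity $F$ is constant, $t$ increases, and $\rho$ oscillates between the two
roots of $\beta=F$. We will choose $\psi$ so that $F$ is divided by $e$ each
time the curve moves outward.

Let $c_j=e^{-3-j}\beta(3)$ for $j\ge0$, and define $\rho_j\ge3$ by
$\beta(\rho_j)=e^3c_j$. Fix a smooth function $\chi\colon\R\to[0,1]$ that is
supported in $[0,3]$, nondecreasing on $[0,1]$ and equal to $1$ on $[1,2]$.
Start the curve at $t=0$ with $\alpha=\pi/2$, at the smaller root of
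$\beta=c_0$. Put $\psi=0$ for $t\le0$, so that the curve is periodic there.

Suppose that the curve begins its $j$-th outward passage with $F=c_j$. As long
as $\rho\in[\rho_j-1,\rho_j+2]$ and $F\in[c_j/e,c_j]$, we have
$e^{-5}\le\sin\alpha\le e^{-1}$, and therefore
\begin{equation}\label{speed}
\frac{dt}{d\rho}=e^{-\psi}\tan\alpha\,\cosh\rho\ge e^{-7}\cosh\rho_j .
\end{equation}
Let $t_j$ be the height at which the curve reaches $\rho_j$. Continue it with
$\psi=\chi(\rho-\rho_j)$ until it reaches $\rho_j+1$, at a height $t_j'$. By
(\ref{F}), $F$ decreases from $c_j$ to $c_{j+1}$ on this arc.

Let $H_j$ be the set of heights within distance $e^{-8}\cosh\rho_j$ of
$[t_j,t_j']$. Choose $\eta_j\colon\R\to[0,1]$ equal to $1$ on $[t_j,t_j']$,
supported in $H_j$, and with $|\eta_j^{(m)}|\le C_m(\cosh\rho_j)^{-m}$ for
constants $C_m$ independent of $j$. Define
\[
\psi=\chi(\rho-\rho_j)\,\eta_j(t)\quad\text{for }t\in H_j,
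\]
and put $\psi=0$ at heights outside all the $H_j$. By (\ref{speed}), the part of
the curve in $H_j$ below $t_j$ has $\rho\in[\rho_j-1,\rho_j]$, where $\psi=0$.
The part in $H_j$ above $t_j'$ has $\rho\in[\rho_j+1,\rho_j+2]$, where
$\partial_\rho\psi=0$. So the cutoff causes no further change in $F$. The curve
leaves $H_j$ with $F=c_{j+1}$, turns around and returns toward the axis, where
the next passage begins.

The intervals $H_j$ are disjoint, and they diverge by (\ref{speed}). Hence
$\psi$ is smooth, and the curve is the graph of a positive function $\rho(t)$
defined on all of $\R$. It generates a properly embedded minimal annulus. At the
local minima of $\rho$ the parallels are closed geodesics of the annulus. Their
radii are the smaller roots of $\beta=c_j$, which tend to zero. So the annulus
has injectivity radius zero.

It remains to check the ambient geometry. Write $g=|dy|^2+b^2dt^2$ with
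$y\in\R^2$. Given a point $(y_0,t_0)$, use the coordinates $y-y_0$ and
$s=(t-t_0)/\cosh|y_0|$. Then
\[
g=|dy|^2+\wh b^{\,2}ds^2,\qquad \wh b=b\cosh|y_0| .
\]
The derivatives of $\log\cosh|y|$ are bounded on $\R^2$. Together with the
bounds on $\eta_j$, this shows that $\log\wh b$ and all its derivatives are
bounded on each compact set of the new coordinates, uniformly in $(y_0,t_0)$.
Thus $g$ has positive injectivity radius, and its curvature is bounded with all
derivatives. It also follows that every pointed limit is a metric on $\R^3$ of
the form $|dy|^2+b_\infty^2ds^2$. In any metric of this form the horizontal
planes are totally geodesic, so the maximum principle excludes closed minimal
surfaces. \hfill$\Box$

\end{document}
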